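# Rank-1 lattices with logarithmic partial quotients: Zaremba's three-dimensional bound for most moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zaremba conjectured that every $N$ admits a three-dimensional rank-1 lattice with figure of merit $\gg N/\log N$. We prove this bound for a set of moduli of lower density arbitrarily close to one, and for the same proportion of the primes. The Minkowski–Voronoi continued fractions of these lattices have partial quotients $O(\log N)$.

## 1. Introduction

The partial quotients of a reduced fraction $a/N$ are small exactly when $k\|ak/N\|$ stays away from zero for $0<k<N$. Bourgain and Kontorovich [BK] proved that almost every $N$ has such a numerator. This paper studies the same question for triples $(a,b,N)$.

For an integer vector $h$ put $r(h)=\prod_i\max(1,|h_i|)$. Call $N$ *$\varepsilon$-good* if there are $a,b$ coprime to $N$ such that

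$$r(h)\ge \frac{\varepsilon N}{\log N}\quad\text{whenever } h\ne0,\ \ h_1+ah_2+bh_3\equiv0 \pmod N, \tag{1}$$

$$\Big\|\frac kN\Big\|\,\Big\|\frac{ak}N\Big\|\,\Big\|\frac{bk}N\Big\|\ge\frac{\varepsilon}{N\log N}\quad\text{for } 0<k<N. \tag{2}$$

**Theorem 1.1.** *There is an absolute $\kappa>0$ with the following property. If $0<\varepsilon<1$ and $P\ge P_0(\varepsilon)$, then all but $O(\varepsilon^\kappa P)$ integers in $[P,2P]$, and all but $O(\varepsilon^\kappa P/\log P)$ primes in $[P,2P]$, are $\varepsilon$-good.*

Thus one fixed $\varepsilon$ works for 99% of the integers and 99% of the primes. Any function $\varepsilon(N)\to0$ works for almost all of them.

**Multidimensional continued fractions.** Let $\Gamma(a,b,N)$ be the lattice generated by $(1,a,b)$, $(0,N,0)$ and $(0,0,N)$. Karpenkov and Ustinov [KU, Problem 2] ask for infinite families of finite Minkowski–Voronoi continued fractions with bounded or slowly growing partial quotients. These quotients are the coefficients of the transitions between adjacent triples of relative minima.

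**Corollary 1.2.** *Suppose (2) holds. If the minima at a vertex of the Minkowski–Voronoi complex of $\Gamma(a,b,N)$ are linearly independent, then they express the minima at every adjacent vertex with coefficients of modulus at most $6\varepsilon^{-1}\log N$.*

*Proof.* By Minkowski's theorem the parallelepipeds of the two vertices have volume at most $N^2$. Their intersection contains a minimum off the axes, so its volume is at least $\varepsilon N^2/\log N$. The smallest box containing both therefore has volume at most $\varepsilon^{-1}N^2\log N$. A nonzero determinant of lattice vectors is at least $N^2$, and Cramer's rule gives the claim. ∎

**Good lattice points.** The minimum of $r(h)$ in (1) is the figure of merit of the Korobov cubature rule. Averaging gives $\gg N/\log^{s-1}N$ in dimension $s$ (Bakhvalov, Zaremba [Z]), and Zaremba conjectured the exponent $s-2$; see [N, Ch. 5]. For $s=2$ this is the conjecture on bounded partial quotients, treated in [BK] and, for all denominators, in the recent preprints [Sh, Zh].

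For $s=3$ I know of no published improvement on $N/\log^2N$. In (2), averaging likewise gives $\log^2N$ in place of $\log N$ (Cusick, Shkredov; see [I]), and Illarionov [I] shows that this is the typical order. The real analogue of (2) was conjectured by Badziahin and Velani [BV] and proved up to a factor $\log\log$ by Badziahin [Ba].

**Outline of the proof.** We obtain the lattice from three integer vectors with determinant $N$, and reduce (1) and (2) to one condition on each pair of vectors. We must then count triangles of given determinant in three sparse graphs.

The main estimate says that the parameter of a pair $(u,v)$ is equidistributed against arbitrary weights $A(u)B(v)$, almost down to the finest scale. An induction on scales then shows that our graphs are pseudorandom. The use of pseudorandom majorants follows the transference method of Green and Tao, particularly its $L^2$ form [HR] and the densification of [CFZ]. As in [BK], the circle method handles the modulus.

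The proof is not explicit, and it does not give a single $\varepsilon$ for a set of density exactly one.

**Organization.** Section 2 gives the reduction to pairs. Sections 3 and 4 prove the equidistribution estimate. Section 5 constructs the graphs, Section 6 concludes the proof, and Section 7 lists open questions.

## 2. Basic notions and definitions

### 2.1. Notation and two counting lemmas

The positive constants $C,c$ may change from line to line. A bound $\ll X^{o(1)}$ means $\ll_\epsilon X^\epsilon$ for every $\epsilon>0$. We write $e(t)=e^{2\pi it}$.

The groups $G=\mathrm{SL}_3(\mathbb R)$ and $G_{\mathbb Z}=\mathrm{SL}_3(\mathbb Z)$ act on row vectors, and $(\sigma\phi)(z)=\phi(z\sigma)$. Using operator norms, put
$$\operatorname{ht}(g)=\max(|g|,|g^{-1}|),\qquad \mathcal B(R)=\{\sigma\in G_{\mathbb Z}:\operatorname{ht}\sigma\le R\}.$$
A pair $(u,v)$ in $\mathbb Z^3$ is *unimodular* if $u\times v$ is primitive.

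**Lemma 2.1.** *We have $|\mathcal B(R)|\ll R^{4+o(1)}$. The operator $\sum_{\sigma\in\mathcal B(R)}\sigma$ has $\ell^2$ norm*

- *$\ll R^{3+o(1)}$ on nonzero vectors and on pairs of rank one;*
- *$\ll R^{2+o(1)}$ on independent pairs and on $G_{\mathbb Z}$.*

*Proof.* Apply Schur's test with weight $|z|^{-1}$ in the first case and $(|u||u\times v|)^{-1}$ in the second. On $G_{\mathbb Z}$, let $u,v$ be the last two rows.

Moving $\sigma$ within a small fixed neighbourhood changes the weights by bounded factors, so we may integrate over $\operatorname{ht}g\le2R$ instead. In Cartan coordinates $g=kak'$, the Haar density is $\ll(|a||a^{-1}|)^2$. On average over $k$, the first weight is multiplied by $O(|a|^{-1+o(1)})$. The second is multiplied by Harish-Chandra's function $\Xi(a)\ll(|a||a^{-1}|)^{-1+o(1)}$. Now integrate over $a$. ∎

**Lemma 2.2.** *The congruence $u\times v\equiv0\pmod d$ holds for a proportion $\ll d^{-2+o(1)}$ of residue pairs. For $1\le d_0\le X\le X'$,*
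$$\sum_{d>d_0}\#\{|u|\le X,\ |v|\le X':\ d\mid u\times v\ne0\}\ll d_0^{-1/2}(XX')^3.$$

*Proof.* For $d=p^k$, sorting $u$ by its divisibility by $p$ gives a proportion at most $2p^{-2k}$. This proves the first claim.

For the second, write $u=t\bar u$ with $\bar u$ primitive, and put $d'=d/(d,t)$. Then $\bar u\times v$ is a nonzero multiple of $d'$ in a planar integer lattice of covolume $|\bar u|$. Each value comes from $\ll X'/|\bar u|$ vectors $v$. So there are $\ll X'^3/d'^2+X'^2/d'$ choices of $v$, and none if $d'>XX'$. Sum over $d$, and over the $O(X^3/t^3)$ vectors $u$ for each $t$. ∎

### 2.2. From triples of vectors to lattices

Let $n(\alpha)$ be the identity matrix with its first row replaced by $(1,\alpha_1,\alpha_2)$. For *sizes* $x,y\ge1$ put $D=\operatorname{diag}(xy,x^{-1},y^{-1})$.

The column lattice $Dn(\alpha)\mathbb Z^3$ depends only on $\alpha\in\mathbb T^2$. Its oriented bases are the matrices $Dn(\alpha)\gamma$ with $\gamma\in G_{\mathbb Z}$. We always write $u,v$ for the last two rows of $\gamma$, and $\ell$ for the first row of $n(\alpha)\gamma$. A union bound gives, for $\lambda<1$,
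$$|\{\alpha: Dn(\alpha)\mathbb Z^3\text{ has a nonzero vector shorter than }\lambda\}|\ll\lambda. \tag{3}$$

**Definition 2.3.** A point $\alpha$ is *$\delta$-regular* for $(x,y)$ if neither of the following systems has a solution.

- **(R1)** $h\in\mathbb Z^2\setminus0$, with $\|h\cdot\alpha\|\le\delta/r(h)$, $\ r(h)|h_1|\le\delta x^2y$ and $r(h)|h_2|\le\delta xy^2$.
- **(R2)** $q\in\mathbb N$ and $b_1,b_2\in\mathbb R$, with $qb_1b_2\le\delta$, $\ b_1\ge\max(\|q\alpha_1\|,\frac q{x^2y})$ and $b_2\ge\max(\|q\alpha_2\|,\frac q{xy^2})$.

A unimodular pair is *admissible* if it forms the last two rows of some $\gamma$ with $\operatorname{ht}(Dn(\alpha)\gamma)\le C_0$ for a $\delta$-regular $\alpha$. Here $C_0$ is a large absolute constant.

Put $X_1=X_2=P^{1/7}$ and $X_3=P^{5/7}$. Let $O_1,O_2$ be the cubes of half-side $1/100$ centred at $e_1,e_2$, and let $O_3=[-\frac1{10},\frac1{10}]^2\times[\frac12,3]$. Set $V_j=\mathbb Z^3\cap X_jO_j$. Pairs in $V_i\times V_j$ are given the sizes $(X_i,X_j)$.

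**Proposition 2.4.** *Let $z_j\in V_j$ and $N=\det(z_1,z_2,z_3)\in[P,2P]$. If $(z_2,z_3)$, $(z_3,z_1)$ and $(z_1,z_2)$ are admissible, then $N$ is $(c\delta\log N)$-good.*

*Proof.* The vectors $h=(z_j\cdot m)_j$, with $m\in\mathbb Z^3$, form a lattice of index $N$. By unimodularity each $e_j$ has order $N$ in the quotient. So this is the lattice in (1) for some $a,b$ coprime to $N$.

Suppose $h\neq0$ and $r(h)\le c\delta P$. Say $|h_j|/X_j$ is largest for $j=1$; the other cases are the same. Then $|m|\ll|h_1|/X_1$. Take $\alpha$ and $\ell$ belonging to $(z_2,z_3)$, and put $h'=(h_2,h_3)$. We have
$$\|h'\cdot\alpha\|\le|\ell\cdot m|\ll\frac{|h_1|}P=\frac{r(h)}{Pr(h')},\qquad r(h')|h_j|\le \frac{r(h)X_j}{X_1}\quad(j=2,3).$$
For small $c$ this solves (R1), a contradiction.

Next let $(k_1,k_2,k_3)\equiv(k,ak,bk)\pmod N$, with $0<k<N$. The vector $\sum k_jz_j/N$ is integral. Say $|k_j|X_j$ is smallest for $j=1$. Since
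$$z_1/N=\ell+O(X_2^{-2}X_3^{-1})z_2+O(X_2^{-1}X_3^{-2})z_3,$$
this vector equals $k_1\ell+O(|k_2|/P)z_2+O(|k_3|/P)z_3$. So $q=|k_1|$, $b_1=C|k_2|/P$ and $b_2=C|k_3|/P$ satisfy the last two inequalities of (R2). Hence $|k_1k_2k_3|\gg\delta P^2$, which gives (2). ∎

## 3. Matrix coefficients on $\ell^2(\mathbb Z^3)$

In this section $|A|\le1$, and $A$ is supported in $|z|\le X$. We improve on Lemma 2.1 once the major arcs have been removed from $A$.

### 3.1. Major arcs

Let $\mathfrak M(Q)\subset\mathbb T^3$ consist of the points within $Q/X$ of some $a/q$ with $q\le Q$. Fix a smooth even function $0\le\varpi\le1$ that equals $1$ on the unit ball and vanishes outside its double.

For $Q\le X^{1/100}$, let $\Pi_Q$ be the operator with Fourier multiplier $\sum\varpi(X(\theta-a/q)/Q)$, summed over reduced $a/q$ with $q\le Q$. Then $\Pi_QA(z)=\Theta(z/X,z)$, where
$$\Theta(s,z)=\sum_{a/q}g_{a/q}(s)e(a\cdot z/q),\qquad g_{a/q}(s)=\sum_zA(z)e(-a\cdot z/q)k_s(z), \tag{4}$$
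and $k_s(z)=(Q/X)^3\hat\varpi(Q(s-z/X))$.

Call $\phi$ *$(X,Q)$-spread* if the following hold.

- We have $\phi\ll Q^8$, and $\phi(z)\ll_j(Q|z|/X)^{-j}$ for all $j$ when $|z|\ge2X$.
- On every residue class modulo $d\le X^{1/10}$, in every cube of side $X^{1/2}$, the mean of $|\phi|^2$ is $\ll(dQ)^{o(1)}$.

**Lemma 3.1.** *For every $X'\ge Q^{100}$, the function $\Theta(z/X',z)$ is $(X',Q)$-spread.*

*Proof.* The first condition is clear. On a cube we may freeze $s$, since $\nabla_s\Theta\ll Q^5$. By the large sieve it then suffices to bound the mean of $|\Theta(s,\cdot)|^2$ on a class modulo $d$ in $\hat{\mathbb Z}^3$.

Let $\Psi$ be supported on this class, and let $\Psi_Q$ be its part with denominators at most $Q$. Then
$$|\langle\Theta(s,\cdot),\Psi\rangle|\le\sum_z|k_s(z)\Psi_Q(z)|.$$
Split each denominator as $q_1q_2$, with $q_1\mid d^\infty$ and $(q_2,d)=1$, and apply Möbius inversion in $q_1$. This writes $\Psi_Q$ as a signed sum of $(dQ)^{o(1)}$ functions $\psi=E_t\Pi'\Psi$. Here $\Pi'$ is an orthogonal projection acting only at the primes not dividing $d$. The operator $E_t$ is conditional expectation modulo $t\le Q$, acting at the primes dividing $d$.

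With $t'=(t,d)$, the function $\psi$ is supported on one class modulo $t'$, and $\|\psi\|_2\le(t'/d)^{3/2}\|\Psi\|_2$. Its denominators are at most $Q$. Cauchy–Schwarz and the large sieve give
$$\sum|k_s\psi|\ll t'^{-3/2}\|\psi\|_2\le d^{-3/2}\|\Psi\|_2.$$
The lemma follows by duality. ∎

### 3.2. A bilinear sum

For a unimodular pair $p=(u,v)$, put $w=u\times v$. Let $g_p\in G$ have rows $w/|w|^2,u,v$. Define $\alpha(p)\in\mathbb T^2$ by $g_p\in n(\alpha(p))G_{\mathbb Z}$.

Every independent integer pair has a unique representation
$$Mp=(m_1u,\ m_2u+m_3v),\qquad m_1>0,\quad 0\le m_2<m_3,$$
with $p$ unimodular. Its cross product has greatest common divisor $\det M=m_1m_3$.

**Lemma 3.2.** *Let $|A_1|,|A_2|\le1$ be supported in $|z|\le2X$. If $\det M\le\Lambda$ and $k\in\mathbb Z^2$ satisfies $0<|k|\le\Lambda$, then*
$$\sum_p(A_1\otimes A_2)(Mp)\,e(k\cdot\alpha(p))\ll\Lambda^2X^{6-1/200}.$$

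*Proof.* Here $|u|,|v|\ll X$. Write the $2\times3$ matrix $p$ as $(\mathsf C\,|\,b)$, fix $\mathsf C$, and put $q=|\det\mathsf C|$. Unimodularity means that the column $b$ generates $\mathcal A=\mathbb Z^2/\mathsf C\mathbb Z^2$. We may therefore identify $\mathcal A$ with $\mathbb Z/q$.

Put $f_1=(m_3,-m_2)^T$, $f_2=(0,1)^T$ and $c_1=1/50$. Discard $\mathsf C$ if $q<X^{2-c_1}$ or if the powerful part of $q$ exceeds $X^{c_1}$. Each determinant occurs $\ll X^{2+o(1)}$ times, so this loses a proportion $\ll X^{-c_1/2+o(1)}$.

Also discard $\mathsf C$ if one of $k,f_1,f_2$ generates a subgroup of $\mathcal A$ of index greater than $X^{c_1}$. This index divides the determinants of that vector with both columns of $\mathsf C$. So the proportion lost is $\ll\Lambda^2X^{-c_1}$.

Replacing $w/|w|^2$ by $e_3/w_3$ changes $\alpha(p)$ by $O(X/q^2)$, which is negligible. The new $\alpha$ is a character of $\mathcal A$ with $\alpha\cdot b\equiv\pm1/q$. The phase thus becomes $K(b)=e(\pm k\bar b/q)$, where $\bar b$ is the inverse modulo $q$ and $K=0$ on nonunits.

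Fix $u_3$ modulo $m_3$ and write $b=b_0+sf_1+tf_2$. Now $A_1$ depends only on $s$, and $A_2$ only on $t$. Two applications of Cauchy–Schwarz bound the fourth power of the sum over $s,t$ by
$$X^4\sum_{|h|,|h'|\ll X}\Big|\sum_{s,t}W_{h,h'}(s/X,t/X)K_{h,h'}(b)\Big|.$$
The $W_{h,h'}$ are uniformly smooth cutoffs, and
$$K_{h,h'}(b)=K(b)\overline{K(b+hf_1)K(b+h'f_2)}K(b+hf_1+h'f_2).$$

At a prime exactly dividing $q$ and not dividing $2khh'f_1f_2$, this phase has a pole at $b=0$. By Weil's bound and the Chinese remainder theorem, the normalized Fourier coefficients of $K_{h,h'}$ are $\ll X^{-1+3c_1}(q,hh')^{1/2}$.

The characters of $\mathcal A$ are $\gg1/X$ apart in $\mathbb T^2$. So only $\Lambda X^{o(1)}$ of them contribute after Poisson summation in $s,t$. Treating $hh'=0$ trivially, we find that the fourth power is $\ll\Lambda X^{7+4c_1}$. Sum over the residue of $u_3$ and over $\mathsf C$. ∎

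### 3.3. Large balls

**Proposition 3.3.** *There is an absolute $\eta_2>0$ such that the following holds for every sufficiently small fixed $\eta_1>0$. Suppose*
$$X^{\eta_1}\le Q\le X^{2\eta_1},\qquad X^{3-2\eta_2}\le S\le X^{3-\eta_2}.$$
*If $\phi$ is $(X,Q)$-spread and $\hat\phi=0$ on $\mathfrak M(Q^{1/2})$, then*
$$\sum_{\sigma\in\mathcal B(S)}|\langle\phi,\sigma\phi\rangle|^2\ll Q^{-c}S^2X^6.$$

*Proof.* Truncate $\phi$ to $|z|\le2X$, with an error smaller than any power of $X$. Put $\Phi=\phi\otimes\bar\phi$ and $\omega(\sigma)=\omega_0(\sigma/S)\omega_0(\sigma^{-1}/S)$, where $\omega_0\geq0$ is a smooth compactly supported majorant of the unit ball. It suffices to bound $\sum\omega(\sigma)\langle\Phi,\sigma\Phi\rangle$.

*Degenerate pairs.* By Lemma 2.1, pairs of rank at most one contribute $\ll Q^{32}(S^4+S^{3+o(1)}X^3)$, which is acceptable.

For $d_0\le Q$ we have
$$\sum_{d>d_0}\ \sum_{d\mid z\times z'\ne0}\big(|\Phi(z,z')|+|\Phi(z,z')|^2\big)\ll X^{6+o(1)}/d_0. \tag{5}$$
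This follows from Lemma 2.2, using spreadness for $d\le X^{1/10}$ and the bound $\phi\ll Q^8$ for larger $d$.

Let $\Lambda=Q^{c_0}$, with $c_0$ small. Restrict $\Phi$ to $\det M\le\Lambda$, and multiply it by a smooth cutoff to $|z\times z'|\ge X^2/\Lambda$. By (5) and spreadness, the part removed from the independent pairs has squared norm $\ll X^{6+o(1)}/\Lambda$. By Lemma 2.1 the resulting error is $\ll S^2X^{6+o(1)}\Lambda^{-1/2}$.

*Poisson summation.* The action preserves $M$. The elements carrying $p$ to $p'$ are
$$\sigma_\theta=g_p^{-1}n(\theta)g_{p'}=g_p^{-1}g_{p'}+w^T(\theta_1u'+\theta_2v'),\qquad\theta\in\alpha(p)-\alpha(p')+\mathbb Z^2.$$
There is a similar formula for $\sigma_\theta^{-1}$. On the support of the cutoffs, $\omega(\sigma_\theta)$ is therefore a smooth function of $Mp/X$, $Mp'/X$ and $\theta X^3/S$. Its support has size $O(\Lambda^C)$, and its derivatives of order $j$ are $O_j(\Lambda^{Cj})$.

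Apply Poisson summation in $\theta$ and Fourier inversion in the other variables. Up to negligible terms, we obtain the bound
$$\Lambda^C\frac{S^2}{X^6}\sum_{|k|\le X^{3\eta_2}}\sup|T_k|^2,\qquad T_k=\sum_p\Phi(Mp)\,e(\xi\cdot Mp/X)\,e(k\cdot\alpha(p)).$$
The supremum is over $\det M\le\Lambda$ and $|\xi|\le\Lambda^C$. For $k\ne0$, Lemma 3.2 saves a fixed power of $X$. This suffices when $\eta_2$ and $\eta_1$ are small.

*The zero frequency.* In $T_0$, detect unimodularity by $\sum_{d\mid u\times v}\mu(d)$. By (5), the terms with $d>Q^{1/4}$ give $\ll X^{6+o(1)}Q^{-1/4}$.

In the other terms, restore the dependent pairs at a cost $O(Q^CX^3)$. The condition on $Mp$ is then periodic modulo $d\det M\le Q^{1/2}$. Expanding it in characters leaves products of values of $\hat\phi$ on $\mathfrak M(Q^{1/2})$, which are negligible. Taking $c_0$ small completes the proof. ∎

### 3.4. Small balls

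**Proposition 3.4.** *For each $\eta>0$ there is $\kappa'>0$ with the following property. Let $R^\eta\le Q\le R\le X^{\kappa'}$, and let $\phi=e(\theta_0\cdot z)(A-\Pi_QA)$ with $\theta_0\in\mathfrak M(Q^{1/2})$. Then for every $A'\in\ell^2(\mathbb Z^3)$,*
$$\sum_{\sigma\in\mathcal B(R)}|\langle A',\sigma\phi\rangle|\ll_\eta R^{3-\kappa'}X^{3/2}\|A'\|_2 .$$

*Proof.* We may assume that $R$ is large. We must bound $\|\mathcal T\phi\|_2$, where $\mathcal T=\sum_{\mathcal B(R)}s(\sigma)\sigma$ and $|s|\le1$. The idea is to raise $\mathcal T$ to a power large enough for Proposition 3.3 to apply.

Take $\eta_1$ small in terms of $\eta$ and $\eta_2$, and take $\kappa'<\eta_1$. Put $Q_j=Q^{2^j}$, and let $J$ be least with $Q_J\ge X^{\eta_1}$. Split $\phi=\sum_{j\le J}\phi_j$ according to
$$1-\Pi_Q=\sum_{j<J}(\Pi_{Q_{j+1}}-\Pi_{Q_j})+(1-\Pi_{Q_J}).$$
The numbers $t_j=X^{-3}\|\phi_j\|_2^2$ have bounded sum.

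The spectrum of $\phi_j$ avoids $\mathfrak M(Q_j^{1/2})$, and lies in $\mathfrak M(Q_j^3)$ if $j<J$. Each $\sigma$ preserves denominators and distorts distances by a factor at most $R$. So the spectra of the $\mathcal T\phi_j$ overlap $O_\eta(1)$ times, and $\|\mathcal T\phi\|^2\ll\sum\|\mathcal T\phi_j\|^2$.

For $j<J$, both $\phi_j$ and $\mathcal T\phi_j$ have the form $\sum g_{a/q}(z/X)e(a\cdot z/q)$ with band-limited $g_{a/q}$. Keep these $g_{a/q}$, and replace $X$ by $Y_j=Q_j^{1/\eta_1}$. The arcs stay disjoint, so the squared norms divided by the cube of the scale do not change. By Lemma 3.1 the new $\phi_j$ is $(Y_j,Q_j)$-spread. For the last piece put $Y_J=X$.

Choose $k$ such that $S=R^{2k}$ lies in $[Y_j^{3-2\eta_2},Y_j^{3-\eta_2}]$. The coefficients of $(\mathcal T^*\mathcal T)^k$ are supported on $\mathcal B(S)$. By Lemma 2.1 for $G_{\mathbb Z}$, their $\ell^2$ norm is at most $(CR^{2+o(1)})^{2k}$. Cauchy–Schwarz and Proposition 3.3 give
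$$Y_j^{-3}\langle(\mathcal T^*\mathcal T)^k\phi_j,\phi_j\rangle\ll(CR^{3+o(1)})^{2k}Q_j^{-2c}.$$
Jensen's inequality for the spectral measure now yields
$$Y_j^{-3}\|\mathcal T\phi_j\|^2\ll R^{6+o(1)}t_j^{1-1/k}Q_j^{-2c/k}\le R^{6+o(1)}Q_j^{-c/k}(t_j+Q_j^{-c}).$$
Finally $Q_j^{1/k}\ge R^{2\eta_1/3}$. Summing over $j$ proves the proposition. ∎

## 4. Theorem on smoothing

### 4.1. Tests

Fix sizes $(x,y)$ and a large absolute integer $j_0$. A *basic test of complexity $\Lambda\geq2$* is a function on $\mathbb T^2$ of the form
$$T[A,B](\alpha)=\sum_{\gamma\in G_{\mathbb Z}}A(u)B(v)\chi(Dn(\alpha)\gamma).$$
Here $|A|,|B|\le1$ are arbitrary. The function $\chi$ is supported in $\operatorname{ht}\le\Lambda$, and its derivatives of order at most $j_0$ are bounded by $\Lambda$.

A *test of complexity $\Lambda$* is a linear combination of such functions and the constant $1$, with coefficients of total modulus at most $\Lambda$. It is bounded by $\Lambda^C$.

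Fix a smooth even probability density $\varsigma$ on the unit disc, and put
$$S_RT(\alpha)=\int\varsigma(\theta)\,T\Big(\alpha+\Big(\frac{R\theta_1}{x^2y},\frac{R\theta_2}{xy^2}\Big)\Big)d\theta .$$
The shift multiplies $Dn(\alpha)$ on the left by $n(R\theta)$. Hence $S_RT$ is a test of complexity $(\Lambda R)^C$.

A product of two tests has complexity $\Lambda^C$. To see this, write the second summation variable as $\gamma\sigma$ with $\sigma\in\mathcal B(\Lambda^2)$.

**Theorem 4.1.** *There is $\kappa_1>0$ such that every test of complexity $\Lambda$ satisfies*
$$\Big\|S_RT-\int T\Big\|_2\ll\Lambda^CR^{-\kappa_1}\qquad(1\le R\le\min(x,y)^{\kappa_1}).$$

We may assume that $T$ is basic and that $\Lambda$ is at most a small power of $R$. It suffices to approximate $S_RT$ by some constant.

Truncate $A$ and $B$ to balls of radii $\Lambda x$ and $\Lambda y$, and use these radii as the scales in Section 3. Put $Q=R^\eta$, $A^\flat=\Pi_QA$ and $A^\sharp=A-A^\flat$, and likewise for $B$. Then
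$$T=T[A^\flat,B^\flat]+T[A^\sharp,B]+T[A^\flat,B^\sharp].$$

### 4.2. The first term

We use effective equidistribution of expanding horospheres [KM] in the following form. Let $\Psi$ be compactly supported on the quotient of $G$ by the principal congruence subgroup of level $q$. Suppose $g\mathbb Z^3$ has no nonzero vector shorter than $\lambda\le1$. Then, with $a_R=\operatorname{diag}(R^{2/3},R^{-1/3},R^{-1/3})$,
$$\int\varsigma(\theta)\Psi(a_Rn(\theta)g)\,d\theta=\int\Psi+O\big((q/\lambda)^CR^{-c}\|\Psi\|_{C^{j_0}}\big).$$
The thickening proof in [KM] is uniform in $q$, because property (T) makes the decay of matrix coefficients uniform.

By (4), $T[A^\flat,B^\flat]$ is a sum of $O(Q^8)$ functions $\Psi(Dn(\alpha))$, of level at most $Q^2$ and norm at most $(Q\Lambda)^C$. Take $g=a_R^{-1}Dn(\alpha)$, and use (3) for the sizes $(xR^{-1/3},yR^{-1/3})$. The $L^2$ distance from $S_RT[A^\flat,B^\flat]$ to a constant is then
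$$\ll(Q\Lambda)^C(\lambda^{1/2}+\lambda^{-C}R^{-c}).$$
Choose $\lambda$ to be a small negative power of $R$, and then fix $\eta$ small. This saves a power of $R$.

### 4.3. The other two terms

By symmetry it suffices to treat $T'=T[A^\sharp,B]$ with $B$ spread and supported in $|v|\le\Lambda y$. Note that $\|T'\|_2^2\ll\Lambda^CR^{o(1)}$.

The quantity $\|S_RT'\|_2^2$ is the average of the autocorrelation of $T'$ against $\varsigma*\varsigma$. Let $\Delta\le\Delta_1$ be small powers of $R$. Smoothly removing $|\theta|\le1/\Delta$ costs $O(\Lambda^CR^{o(1)}\Delta^{-2})$. Call the remaining weight $\varsigma_1$.

Write the two summation variables as $\gamma$ and $\gamma\sigma$, and unfold the integral over $\alpha$. With $s_p=Dg_p$, we obtain
$$\frac1{(xy)^3R^2}\sum_\sigma\sum_{p\text{ unimodular}}A^\sharp(u)\overline{A^\sharp(u\sigma)}\,B(v)\overline{B(v\sigma)}\;\Omega_\sigma(p,p\sigma), \tag{6}$$
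where
$$\Omega_\sigma(p,p')=\iint\chi(n(\xi)s_p)\,\overline{\chi(n(\xi')s_{p'})}\;\varsigma_1\Big(\frac{\xi'-\xi-t_\sigma}R\Big)d\xi\,d\xi'.$$
Here $t_\sigma$ consists of the $(1,2)$ and $(1,3)$ entries of $s_p\sigma s_{p'}^{-1}$.

Only elements with $R/(\Delta\Lambda^2)\ll|\sigma^{\pm1}|\ll\Lambda^2R$ contribute. For these, regard $\Omega_\sigma$ as a function of the twelve real variables $u/x,v/y,u'/x,v'/y$. It is supported in a ball of radius $O(\Lambda)$ and has $C^{j_0}$ norm $\ll(\Lambda\Delta)^C$. Its Fourier transform is therefore $\ll(\Lambda\Delta)^C(1+|\zeta|)^{-j_0}$, uniformly in $\sigma$.

The conditions $|v|,|v\sigma|\le\Lambda y$ confine each of $v$ and $v\sigma$ to a slab of relative thickness $O(\Delta\Lambda^2/R)$. For $d\le\min(x,y)^{1/10}$, spreadness and Cauchy–Schwarz give
$$\sum_{v\equiv v_0\ (d)}|B(v)B(v\sigma)|\ll(dR)^{o(1)}(\Lambda\Delta)^C\frac{y^3}{Rd^3}. \tag{7}$$
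The corresponding bound holds for $A^\sharp$ on the support of $\Omega_\sigma$.

Detect unimodularity by Möbius inversion. By (7) and Lemmas 2.1 and 2.2, the terms with $d>\Delta_1$ contribute to (6) at most
$$O\big((\Lambda\Delta)^CR^{o(1)}\Delta_1^{-1/2}+R^C\min(x,y)^{-1/20}\big).$$

For $d\le\Delta_1$, expand the congruence in characters and $\Omega_\sigma$ in its Fourier integral. The sums over $u$ and $v$ separate. Bound the sum over $v$ by (7) with modulus $1$. Bound the sum over $\sigma$ and $u$ by Proposition 3.4 if $\Lambda|\zeta|\le Q^{1/2}$, and by Lemma 2.1 otherwise. The total is
$$\ll(\Lambda\Delta\Delta_1)^CR^{o(1)}(R^{-\kappa'}+Q^{-1/2}).$$
Choose $\Delta_1$, and then $\Delta$, to be sufficiently small powers of $R$. This proves Theorem 4.1. ∎

## 5. Construction of admissible pairs

Fix one of the three pairs of sizes from Section 2.2, and call it $(x,y)$. Put $L=\lceil\log_2P\rceil$. *Level $n$* refers to the sizes $x_n=x^{n/L}$ and $y_n=y^{n/L}$. These are at least $2^{n/8}$, and they at most double from one level to the next.

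### 5.1. Bad vectors

Let $0<\delta'<1$. Call a nonzero integer vector $v$ *$y$-bad* if some $m\in\mathbb Z^3\setminus0$ satisfies
$$|m|^2\max(1,|m\cdot v|)\le\delta'y\qquad\text{or}\qquad0<|m|\,|m\times v|^2\le\delta'y^2 .$$

**Lemma 5.1.** *For any $y\geq1$ and $\Lambda\ge2$, there are $\ll\Lambda^2\delta'y^3\log(\Lambda y)$ such vectors with $|v|\le\Lambda y$.*

*Proof.* We may take $m$ primitive. In the first case each $m$ accounts for $\ll(\delta'y/|m|^2)(\Lambda y)^2/|m|$ vectors. Sum over $|m|\le y^{1/2}$.

In the second case, reducing $m$ modulo $v$ lets us assume $|m|\ll\Lambda y$. If $|m|\asymp K$, then $w=m\times v$ is orthogonal to $m$ and has length $\ll H=y(\delta'/K)^{1/2}$. There are $\ll K^2H^2$ pairs $(m,w)$: fix the shorter vector and count the other in its orthogonal lattice. Each pair comes from $\ll\Lambda y/K$ vectors $v$. So each dyadic range of $K$ contributes $\ll\Lambda\delta'y^3$. ∎

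Call $\alpha$ *acceptable at level $n$* if its lattice at that level has a basis of height at most $\Lambda$ in which $u$ is not $x_n$-bad and $v$ is not $y_n$-bad.

**Lemma 5.2.** *A point acceptable at levels $1,\dots,L$ is $\delta$-regular, with $\delta=c\Lambda^{-5}\delta'$.*

*Proof.* Suppose (R1) or (R2) has a solution, and take the least level $n$ at which it is still a solution. Since $\delta<1$, we have $n\ge1$. Use the acceptable basis at that level.

For (R1), minimality gives, say, $r(h)|h_1|>\delta x_n^2y_n/8$. The lattice vector attached to $h$ then has length $\ll|h_1|/x_n$. Its coordinate vector $m$ satisfies $|m|\ll\Lambda|h_1|/x_n$ and $m\cdot v=h_2$. Hence $|m|^2\max(1,|m\cdot v|)\ll\Lambda^2\delta y_n$, and $v$ is bad.

For (R2), minimality gives, say, $b_1<8q/(x_n^2y_n)$. Then $b_1x_n\asymp q/(x_ny_n)\le b_2y_n$. There is an integer vector $m=q\ell+\beta_1u+\beta_2v$ with $|\beta_i|\le b_i$. It satisfies
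$$|m|\ll\Lambda b_2y_n,\qquad0<|m\times v|\ll\Lambda^2q/x_n .$$
So $|m||m\times v|^2\ll\Lambda^5qb_1b_2y_n^2$, and again $v$ is bad. Both cases contradict acceptability. ∎

### 5.2. A Cantor set

At level $n$, divide $\mathbb T^2$ into dyadic rectangles whose sides are the largest powers of $2$ not exceeding $x_n^{-2}y_n^{-1}$ and $x_n^{-1}y_n^{-2}$.

Put $K_n=\mathbb T^2$ for $n\le0$. For $n\geq1$, let $K_n$ be the union of the level $n$ rectangles in $K_{n-1}$ all of whose points are acceptable at level $n$. Write $F_n=1_{K_n}/|K_n|$.

**Proposition 5.3.** *There are absolute $\eta,m_0>0$ with the following property. For every small $\tau>0$ and all large $P$, one can choose $\Lambda\le\tau^{-C}$ and $\delta'\ge\tau^C/L$ so that, for all $n\le L$:*

1. *$|K_n|\ge2^{-\tau}|K_{n-1}|$;*
2. *$|\int(F_{n-m}-1)T|\le2^{-\eta m}$ for every $m\ge m_0$ and every level $n$ test $T$ of complexity $2^{\eta m}$.*

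*Proof.* Assume statement 1 below level $n$. We prove statement 2 by downward induction on $m$. It is trivial for $m\ge n$.

Let $R=2^{cm}$ with $c$ small, and put $\tilde T=S_RT-\int T$. The function $F_{n-m}$ is constant on rectangles whose sides are $\gg2^{m/8}$ times those at level $n$. Smoothing changes the integral of $T$ over such a rectangle only by a boundary term. For small $\eta$ and large $m_0$, this and Theorem 4.1 give
$$\Big|\int F_{n-m}(T-S_RT)\Big|\le2^{-2\eta m},\qquad\|\tilde T\|_2\le2^{-3\eta m}.$$

The key point is that $|\tilde T|^2$ is again a test. Its complexity is at most $2^{Cm}\le2^{\eta Mm}$ for an absolute integer $M\ge6$. Also $F_{n-m}\le2^{\tau Mm}F_{n-Mm}$. The induction hypothesis at $Mm$ therefore gives
$$\Big|\int F_{n-m}\tilde T\Big|^2\le2^{\tau Mm}\int F_{n-Mm}|\tilde T|^2\le2^{\tau Mm+1-6\eta m}.$$
This proves statement 2 when $\tau M\le\eta$.

For statement 1, consider a point of a discarded rectangle. Either it has no basis of height at most $\Lambda/3$, or it has such a basis with a bad row. We cover each event by a test.

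Take a bump $\chi\geq0$ equal to $1$ on $\operatorname{ht}\le\Lambda/9$ and supported in $\operatorname{ht}\le\Lambda/3$. Put $\Sigma(g)=\sum_\gamma\chi(g\gamma)$. Choose a smooth $\vartheta\geq0$ with $t\vartheta(t)\le1$, and with equality for $t\ge1$. The weight $\chi\,\vartheta(\Sigma)$, with $A=B=1$, defines a test $0\le T_0\le1$. By (3) and reduction theory, $\int(1-T_0)\ll\Lambda^{-1/2}$.

Let $T_1$ be the sum of the two tests with weight $\chi$ that detect a bad $u$ and a bad $v$. Lemma 5.1 gives $\int T_1\ll\Lambda^C\delta'L$.

The test $1-T_0+T_1$ is nonnegative, is at least $1$ on the discarded set, and has complexity $\Lambda^C$. Apply statement 2 with $m\asymp\log\Lambda$ sufficiently large. We get
$$1-\frac{|K_n|}{|K_{n-1}|}\ll\Lambda^{C\tau}\big(\Lambda^{-1/2}+\Lambda^C\delta'L\big).$$
Taking $\Lambda=\tau^{-4}$ and $\delta'=\tau^2\Lambda^{-C}/L$ proves statement 1. ∎

### 5.3. The kernels

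From now on $\delta\ge\tau^C/L$ is given by Lemma 5.2. The sets $V_j$ carry uniform probability measures. All operator norms and Schatten norms $\|\cdot\|_{S_p}$ refer to these measures.

Fix a smooth compactly supported $\chi\ge0$ with $\int\chi(n(\xi)s_p)\,d\xi=1$ for all $p$ in the relevant product $V_i\times V_j$. For a unimodular $p$ there, completed to $\gamma$, put
$$\nu_m(p)=(xy)^3\int_{\mathbb R^2}F_{L-m}(\alpha)\chi(Dn(\alpha)\gamma)\,d\alpha.$$
Put $\nu_m=0$ on the other pairs, and let $U$ be the indicator of the unimodular pairs. Then $\nu_m=U$ for $m\ge L$, and $\nu_0$ is supported on admissible pairs.

Proposition 5.3 gives, for $m\le m'$ and $|A|,|B|\le1$,
$$0\le\nu_m\le2^{\tau(m'-m)}\nu_{m'},\qquad\mathbb E\,(\nu_m-U)(A\otimes B)\ll2^{-\eta m}. \tag{8}$$
Since $\|F_L-F_{L-m}\|_1\ll\tau m$, taking $m\asymp\tau^{-1/2}$ also gives $\mathbb E\,(\nu_0-U)(A\otimes B)\ll\tau^{1/2}$.

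**Lemma 5.4.** *For small $\tau$,*
$$\|\nu_m\|_{S_3}\ll1,\qquad\|\nu_m-U\|_{S_3}\ll2^{-cm},\qquad\|\nu_0-U\|_{S_3}\ll\tau^c.$$
*For $0<\lambda<1$ there is a real kernel $H$ with $\|\nu_0-H\|_{S_3}\ll\lambda^{1/4}$ and*
$$\mathbb E_u(\mathbb E_vH^2)^2+\mathbb E_v(\mathbb E_uH^2)^2\ll\lambda^{-C\tau}.$$

*Proof.* Let $E,E'$ be sets of measures $a,a'$. Using (8) with $m'=\max(m,\lceil\eta^{-1}\log_2(1/aa')\rceil)$, we get
$$\mathbb E\,\nu_m1_{E\times E'}\ll(aa')^{1-C\tau}. \tag{9}$$
Decomposing into level sets shows that $\nu_m$ and its transpose map $L^{8/7}$ boundedly into $L^8$. Interpolating with the $L^\infty\to L^1$ bounds above gives
$$\|\nu_m-U\|_{2\to2}\ll2^{-cm},\qquad\|\nu_0-U\|_{2\to2}\ll\tau^c.$$

Let $H=\sum_{i\le J}\lambda_i\phi_i\otimes\psi_i$ be the part of $\nu_m$ with singular values above $\lambda$. The singular functions have $L^8$ norm $\ll1/\lambda_i$. For a set $E$ of rows of measure $a$, put
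$$t=\|1_EH\|_2^2=\mathbb E\,\nu_m1_EH.$$
Apply Cauchy–Schwarz, (8) and (9), and expand $H^2$ to use the operator bound for $\nu_{m'}-U$. This gives
$$t^2\le\mathbb E[\nu_m1_E]\;\mathbb E[\nu_m1_EH^2]\ll a^{1-C\tau}2^{\tau(m'-m)}\big(t+2^{-cm'}J^2\lambda^{-2}\big).$$
Choose the least $m'\geq m$ for which the last term is at most $a$. Then $t\ll a(J/\lambda a)^{C\tau}$.

With $a=1$ we have $t\ge J\lambda^2$, so $J\ll\lambda^{-9/4}$. Thus $\|\nu_m\|_{S_{5/2}}\ll1$, and all the $S_3$ bounds follow. For general $E$ we now have $t\ll a^{1-C\tau}\lambda^{-C\tau}$, which gives the moment bound for rows. Columns are treated in the same way. ∎

## 6. Triangles with a given determinant

Write $Y=P^{1/7}$ and $X=P^{5/7}$. Using the three kernels $\nu_0$, put
$$Z(N)=P\cdot\mathbb E\big[\nu_0(z_2,z_3)\,\nu_0(z_3,z_1)\,\nu_0(z_1,z_2)\,1_{\det=N}\big].$$
Define $Z_0$ in the same way with the kernels $U$. By Proposition 2.4, every $N\in[P,2P]$ with $Z(N)>0$ is $\tau^C$-good.

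By Möbius inversion and Lemma 2.2, a positive proportion of pairs $(z_1,z_2)$ are unimodular. Complete such a pair to an oriented basis by $z_0$, and write $z_3=sz_1+tz_2+Nz_0$. The other two pairs are unimodular exactly when $(st,N)=1$.

The point $(s,t)$ ranges over a region of diameter $\ll X/Y$. For $N\in[P,2P]$ this region contains a square of side $\gg X/Y$. Hence
$$Z_0\ll1,\qquad Z\ll P^{3\tau},\qquad Z_0(N)\gg(\varphi(N)/N)^2\quad(P\le N\le2P). \tag{10}$$

Let $\mathfrak N(Q)\subset\mathbb T$ consist of the points within $Q/P$ of some $a/q$ with $q\le Q$. Its measure is $\ll Q^3/P$.

For $\theta\in\mathfrak N(Q)$ and $|z_j|\ll X_j$, the function $e(\theta\det)$ is a periodic factor times a smooth factor. It is therefore a superposition of products $\prod e(\xi_j\cdot z_j)$ of total mass $\ll Q^C$. Multiplication by such a product preserves Schatten norms. Hölder's inequality in $S_3$ and Lemma 5.4 give
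$$\hat Z\ll P\ \text{ on }\mathbb T,\qquad\hat Z-\hat Z_0\ll Q^C\tau^cP\ \text{ on }\mathfrak N(Q). \tag{11}$$

Let $Q_*$ be a power of $2$ with $Q_*\asymp Y^{1/500}$.

### 6.1. Four linear forms

Fix a smooth compactly supported $\psi\ge1_{O_3}$ with $\hat\psi\ge0$. For $u,u'\in V_1$ and $v,v'\in V_2$, let
$$w_1=u\times v,\quad w_2=u\times v',\quad w_3=u'\times v,\quad w_4=u'\times v'.$$
For real $f\in\ell^2(\mathbb Z)$ put
$$J(f)=X^{-3}\sum_z\psi(z/X)\prod_{i=1}^4f(z\cdot w_i)=\int_{\mathbb T^4}\prod_i\hat f(\theta_i)\,W\Big(\sum_i\theta_iw_i\Big)d\theta .$$
Here $W(\xi)=X^{-3}\sum_z\psi(z/X)e(z\cdot\xi)$ is nonnegative. So $|J(f)|\le J(f^+)$, where $\widehat{f^+}=|\hat f|$.

**Lemma 6.1.** *Let $Q\le Q_*$. Suppose $\hat f=0$ on $\mathfrak N(Q)$ and $\int|\hat f|^2=P$. Then*
$$\mathbb E\big[1_{\text{all }w_i\text{ primitive}}\min(J(f^+),Q^{16})\big]\ll Q^{-c}.$$

*Proof.* Assume that $Q$ is large. By the arithmetic–geometric mean inequality and symmetry, we may replace $\prod|\hat f(\theta_i)|$ by $|\hat f(\theta_1)\hat f(\theta_4)|^2$.

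Put $n=w_2\times w_3$ and $d=\gcd(n)$. Each primitive $w$ comes from $O(1)$ pairs in $V_1\times V_2$. By Lemma 2.2 and a volume count, the cases $d>Q^{40}$ and $|n|<Y^4Q^{-40}$ have probability $\ll Q^{-20}$. Discard them.

Integration over $\theta_2,\theta_3$ restricts $z$ to the multiples of $n/d$. Summing over these multiples, and using $d\|t/d\|\ge\|t\|$, bounds our integral by a constant times
$$\frac{dY^4}{|n|}\iint\Big(1+\frac X{Y^4}\|\mathcal P\|\Big)^{-1}\frac{|\hat f(\theta_1)\hat f(\theta_4)|^2}{P^2}\,d\theta_1d\theta_4, \tag{12}$$
where $\mathcal P=\theta_1\,n\cdot w_1+\theta_4\,n\cdot w_4$.

Fix $\theta_1\notin\mathfrak N(Q)$ and $\theta_4$. For given $d$, the quadruple $(u,v,u',v')$ lies in a proportion at most $d^{-2}$ of the classes modulo $d$, because $w_2$ and $w_3$ are primitive and parallel modulo $d$.

Within each class, the event $|n|\le sY^4$ has probability $\ll s^2$ for $s\ge Q^{-40}$. So $Y^4/|n|$ has a bounded moment of order $3/2$ on the retained set.

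Let $\rho=Q^{-c}$. Call $d$ *exceptional* if, in some class modulo $d$, the event $\|\mathcal P\|\le Y^4/(\rho X)$ has probability at least $\rho$. By Hölder's inequality, the contribution to the mean of (12) at these frequencies is
$$\ll\sum_{d\le Q^{40}}\frac1d\big(\rho^{1/3}+1_{d\text{ exceptional}}\big). \tag{13}$$

We use [GT, Lemma 4.5]. Suppose a real polynomial of degree at most $6$, with sixth coefficient $\beta$, lies modulo $1$ in an interval of length $l\le\rho/2$ at $\rho K$ of the points $1,\dots,K$. Then $\|k\beta\|\ll l\rho^{-C}K^{-6}$ for some $1\le k\ll\rho^{-C}$.

The polynomial $\mathcal P$ is homogeneous of degree $6$. At $(u,v,u',v')=(e_1,e_2,e_3,e_3)$ it equals $\pm\theta_1$. For exceptional $d$, average over progressions of length $\lfloor Y/d\rfloor$ whose step is $d$ times this point. The cited lemma gives $\|kd^6\theta_1\|\ll\rho^{-C}d^6/P$.

For small $c$, it follows that $\theta_1$ lies within $Q/P$ of a reduced fraction $a/q$ with $q\mid kd^6$ and $k\le Q^{1/2}$. Since $Q^{500}\ll P$, this fraction is the same for all exceptional $d$. Since $\theta_1\notin\mathfrak N(Q)$, we have $q>Q$, and hence $(d,q)\ge q^{1/12}$.

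The exceptional part of (13) is therefore $\ll q^{-1/12+o(1)}\log Q$. This proves the lemma. ∎

### 6.2. The arcs of large height

**Proposition 6.2.** *For small $\tau$ and every power of two $Q\le Q_*$,*
$$\int_{\mathbb T\setminus\mathfrak N(Q)}\big(|\hat Z|^2+|\hat Z_0|^2\big)\ll Q^{-c}P.$$

*Proof.* We treat $Z$; the proof for $Z_0$ is the same. It suffices to bound $I=P^{-1}\int_{\mathfrak S}|\hat Z|^2$ in two cases:

- (a) $\mathfrak S=\mathfrak N(2Q)\setminus\mathfrak N(Q)$;
- (b) $Q=Q_*$ and $\mathfrak S=\mathbb T\setminus\mathfrak N(Q)$.

Assume $I\ge1/Q$, and define a real function $f$ by $\hat f=I^{-1/2}1_{\mathfrak S}\hat Z$. Put $f_z(u,v)=f(\det(u,v,z))$. Then
$$I^{1/2}=\mathbb E\,\nu_0(v,z)\,\nu_0(z,u)\,\nu_0(u,v)f_z(u,v).$$

In case (a) we have $\int|\hat f|\ll Q^{3/2}$. So $f(\det)$ and $f^+(\det)$ are superpositions of products of total mass $\ll Q^C$. Replace the first two kernels by the kernels $H$ of Lemma 5.4, with $\lambda=Q^{-C'}$. For large $C'$ the error is $O(1/Q)$.

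In case (b) the kernels are already $\ll P^\tau\ll Q^{C\tau}$, and we keep them.

In both cases, bound the bilinear form in $u,v$ by its $S_4$ norm and apply Hölder's inequality in $z$. This gives
$$I^{1/2}\ll Q^{-1}+Q^{C\tau}\big(\mathbb E_z\|\nu_0f_z\|_{S_4}^4\big)^{1/4}.$$
Moreover $\mathbb E_z\|\nu_0f_z\|_{S_4}^4\ll\mathbb E[\nu_0^\square J(f)]$, where $\nu^\square$ denotes the product of $\nu$ over the four pairs.

In case (b), (10) and (11) give $f\ll Q^4$. Also $\nu_0^\square\ll Q^{C\tau}U^\square$. Lemma 6.1 bounds the last mean by $O(Q^{C\tau-c})$.

In case (a), positivity and (8) give
$$\mathbb E[\nu_0^\square J(f)]\le2^{4\tau m}\,\mathbb E[\nu_m^\square J(f^+)]=2^{4\tau m}X^{-3}\sum_z\psi(z/X)\|\nu_mf^+_z\|_{S_4}^4 .$$
We have $\|(\nu_m-U)f_z^+\|_{S_4}\ll Q^C2^{-cm}$. Take $m$ to be a large multiple of $\log 2Q$, and replace $\nu_m$ by $U$. Since $J(f^+)\ll Q^6$, Lemma 6.1 again gives $O(Q^{C\tau-c})$. For small $\tau$ this proves the proposition. ∎

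### 6.3. Conclusion of the proof of Theorem 1.1

Combine (11) and Proposition 6.2, with $Q$ a small power of $1/\tau$. For large $P$ we obtain
$$\sum_N|Z(N)-Z_0(N)|^2\ll\tau^cP. \tag{14}$$
Only $O(sP)$ integers $N\le2P$ have $\varphi(N)/N<s$. By (10), the number of $N\in[P,2P]$ with $Z(N)=0$ is therefore $\ll(s+s^{-4}\tau^c)P$. Optimizing $s$ gives $O(\tau^{c'}P)$.

Now let $E$ be the set of primes in $[P,2P]$ at which $Z$ vanishes, and put $f=1_E\log P$. The restriction theorem for the primes (Bourgain; see [G]) states that $\int|\hat f|^t\ll_tP^{t-1}$ for every $t>2$. By Hölder's inequality, $\int_{\mathfrak N(Q)}|\hat f|^2\ll Q^{o(1)}P$.

By (14) and Proposition 6.2, the integral of $|\hat Z-\hat Z_0|^2$ over the dyadic shell of height $Q$ is $\ll\tau^cQ^{-c}P$. Apply Cauchy–Schwarz on $\mathfrak N(1)$ and on each shell, and use $\int|\hat f|^2\ll P\log P$ outside $\mathfrak N(Q_*)$. With (10) this gives
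$$|E|\log P\ll\sum_Nf(N)\big(Z_0(N)-Z(N)\big)\ll\big(\tau^{c}+Q_*^{-c}\sqrt{\log P}\big)P .$$

Finally, choose $\tau$ with $\tau^C=\varepsilon$. This proves the theorem for small $\varepsilon$, and for the remaining values it is trivial. ∎

## 7. A few words about open questions

Our exceptional set is governed by major arcs of height bounded in terms of $\varepsilon$. On these arcs, (11) gives a small error but not one that tends to zero with $P$.

**Problem 1.** Is there one $\varepsilon>0$ for which a set of density one, or every large $N$, is $\varepsilon$-good?

In dimension $s$, the triangles become simplices in an $(s-1)$-uniform hypergraph. The weights $A(u)B(v)$ become products of functions of $s-2$ vectors each. The linear decomposition in Proposition 3.4 has no evident substitute there.

**Problem 2.** Does Theorem 4.1 have an analogue for $s\ge4$?
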